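\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=3.2cm,top=3.5cm,right=3.2cm,bottom=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Separation distance of nuclei]{On the separation distance of the nuclei in a large molecule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local forms of the stability of matter for ground states of the many--body Schr\"odinger Hamiltonian, with static nuclei of charges between $1$ and $Z$. If the nuclear positions minimize the energy, then each nucleus is surrounded by a harmonic ball that contains no other nucleus, any two nuclei are at distance at least $c/Z$, and the electron density is at most $CZ^3$. The constants $c$ and $C$ are absolute, so they do not depend on the size of the molecule. For nuclei clamped at arbitrary separated positions, such as a finite piece of a crystal, we bound all the correlation functions pointwise, uniformly in the number of particles.
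\end{abstract}

\maketitle

\section{Introduction and main results}

This article is about how crowded ordinary matter can be near a given point. Consider $N\geq 1$ electrons and $M\geq 1$ nuclei with charges $1\leq Z_k\leq Z$, placed at distinct points $R=(R_1,\dots,R_M)$ of $\R^3$. In suitable units the Hamiltonian is
\begin{equation}\label{eq:H}
H_N(R)=\sum_{i=1}^N\bigl(-\Delta_i-V(x_i)\bigr)+\sum_{i<j}\frac{1}{|x_i-x_j|}+\sum_{k<l}\frac{Z_kZ_l}{|R_k-R_l|},
\end{equation}
where $V(x)=\sum_kZ_k|x-R_k|^{-1}$. It acts on the antisymmetric space $\bigwedge^NL^2(\R^3;\C^2)$, and we write $E_N(R)$ for the bottom of its spectrum. A \emph{ground state} is a normalized eigenfunction $\Psi$ with this eigenvalue. One exists whenever $N<1+\sum_kZ_k$, by Zhislin's theorem \cite{Zhislin}. Its \emph{correlation functions} are
\[
\rho^{(m)}(x_1,\dots,x_m)=\frac{N!}{(N-m)!}\sum_{\text{spins}}\int|\Psi|^2\,dx_{m+1}\cdots dx_N,
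\]
with $\rho^{(m)}=0$ for $m>N$, and $\rho=\rho^{(1)}$ is the \emph{electron density}.

We say that $(R,\Psi)$ is a \emph{molecule at equilibrium} if $R$ minimizes $E_N$ over all positions of the nuclei and $\Psi$ is a ground state of $H_N(R)$. Neutral molecules have such an equilibrium, thanks to the van der Waals attraction (see \cite{LT86,Lewin04}). Our results do not assume neutrality.

The stability of matter, proved by Dyson and Lenard \cite{DL} and by Lieb and Thirring \cite{LT75}, states that $E_N(R)\geq -C_Z(N+M)$. For a molecule at equilibrium it leads to $\int\rho^{5/3}\leq C_Z(N+M)$, and hence to the fact that the volume of neutral matter grows at least linearly with the number of particles \cite{Lieb76}. It also underlies the existence of the thermodynamic limit of the energy \cite{LL,Fefferman,HLS}. All these statements concern totals or averages. They leave open the possibility that a very large molecule has a small region where the density is huge, or a pair of nuclei whose distance tends to zero as $M\to\infty$.

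Local bounds are known in simpler models. For Thomas--Fermi type theories with nuclei on a lattice they follow from a nonlinear elliptic equation for the potential \cite{LS,CLL}. For classical charges in a fixed background, an unpublished argument of Lieb gives the separation of minimizers (see \cite{RNS}). It was developed into an exclusion rule by Lieb, Rougerie and Yngvason \cite{LRY}, and bounds at positive temperature were obtained by Armstrong and Serfaty \cite{AS} and by Thoma \cite{Thoma}. For the Hamiltonian \eqref{eq:H}, Solovej \cite{Solovej} and Ruskai and Solovej \cite{RS} bounded bond lengths from below when $M$ is fixed and the charges are large. As far as we know, it has remained open whether the distance between nuclei, or the electron density, admits a bound independent of $M$. The second question is relevant already for nuclei clamped on a lattice, because local bounds are the first step in the construction of infinite systems. We refer to \cite{Lewin25} for a survey of open problems on large Coulomb systems. Here we answer both questions affirmatively.

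Our starting point is the work of Criado del Rey \cite{Criado} on minimal Green energy points on a compact manifold. There, each point of a minimizer minimizes the potential of the others. This fact produces a competitor for an obstacle problem, and so the point cannot lie in the non--contact set, or \emph{harmonic ball}, of another point. It then remains to show that harmonic balls are not too thin. In a molecule the role of the Riemannian volume is played by the electron density. We denote by $B^h_\rho(p,a)$ the harmonic ball with center $p$ and charge $a$ relative to $\rho$ (see Definition \ref{def:ball}). The first step then carries over, as we show in Section \ref{sec:balls}.

\begin{theorem}\label{thm:1}
Let $(R,\Psi)$ be a molecule at equilibrium. Then $R_l\notin B^h_\rho(R_k,Z_k)$ for all $k\neq l$.
\end{theorem}

The difficulty is the second step. The size of these balls depends on an upper bound for $\rho$, which is itself unknown. One would like to apply the same one--point argument to the electrons. However, an electron cannot be moved freely, because of the Pauli principle, and its position is correlated with the long--range field of all the others. We handle both problems with a maximum principle for an operator--valued potential (Proposition \ref{prop:release}). It yields the following result, proved in Section \ref{sec:clamped}, in which the nuclei need not be at equilibrium. Throughout the article $c$ and $C$ are positive absolute constants, and $C_m$ depends only on $m$.

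\begin{theorem}\label{thm:2}
Let $\nu>0$ be such that the open balls $B\bigl(R_k,(Z_k/\nu)^{1/3}\bigr)$ are pairwise disjoint. Then, for every $N$, every ground state of $H_N(R)$ satisfies
\[
\|\rho^{(m)}\|_\infty\leq C_m\,(Z^3+\nu)^m\qquad\text{for all }m\geq 1.
\]
\end{theorem}

Theorem \ref{thm:1} bounds the density of the nuclei by that of the electrons, and Theorem \ref{thm:2} does the opposite. To break this circle we use one more competitor, in which an electron and a nucleus are removed together. This is done in Section \ref{sec:equilibrium} and gives our main result.

\begin{theorem}\label{thm:3}
Let $(R,\Psi)$ be a molecule at equilibrium, with any number of electrons and nuclei. Then
\[
|R_k-R_l|\geq c\,\frac{\max\{Z_k,Z_l\}^{1/3}}{Z}\geq\frac{c}{Z}\qquad\text{for all }k\neq l,
\]
and $\|\rho^{(m)}\|_\infty\leq C_mZ^{3m}$ for all $m\geq1$. In particular, $\rho\leq CZ^3$.
\end{theorem}

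\begin{remark}
The order $Z^3$ of the density bound is optimal, since $\rho(R_1)=Z^3/(8\pi)$ when $N=M=1$ and $Z_1=Z$. We do not claim that the separation bound has the optimal dependence on $Z$. For a fixed number of heavy nuclei the estimates in \cite{Solovej,RS} are better in that respect. What is new here is the uniformity in $M$ and $N$.
\end{remark}

As a consequence, one can pass to an infinite system around any point, with no averaging over translations. Let $\gamma^{(m)}$ be the $m$--particle reduced density matrix, normalized so that its density is $\rho^{(m)}$.

\begin{corollary}\label{cor:limit}
Let $(\Psi_j)_j$ be ground states of systems that either satisfy the hypothesis of Theorem \ref{thm:2} with the same $Z$ and $\nu$, or are at equilibrium with the same $Z$. Then, along a subsequence, $\chi\gamma_j^{(m)}\chi$ converges in trace norm for every $m\geq1$ and every real $\chi\in C_c^\infty(\R^{3m})$.
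\end{corollary}

\section{Harmonic balls and the space reserved for each nucleus}\label{sec:balls}

In this section we define harmonic balls, estimate their size and prove Theorem \ref{thm:1}. We write $U^\sigma=\sigma*|\cdot|^{-1}$, so that $-\Delta U^\sigma=4\pi\sigma$. The density of an $H^1$ wave function belongs to $L^1\cap L^3$. Its potential is therefore continuous and tends to zero at infinity.

\begin{definition}\label{def:ball}
Let $0\leq\rho\in L^1\cap L^3$, $p\in\R^3$ and $a>0$. A \emph{competitor} is a function $w:\R^3\to[-\infty,\infty)$ such that $w-U^\rho$ is subharmonic and $w\leq a|\cdot-p|^{-1}$. Let $w_*$ be the pointwise supremum of all competitors. The \emph{harmonic ball} with center $p$ and charge $a$ is
\[
B^h_\rho(p,a)=\bigl\{x\in\R^3: w_*(x)<a|x-p|^{-1}\bigr\}.
\]
\end{definition}

\begin{remark}
The zero function is always a competitor. This obstacle problem describes the partial balayage of $a\delta_p$ onto $\rho$ (see \cite{GR}), and the harmonic ball is the part of the electron cloud needed to screen the charge at $p$. Such screening sets were used by Baxter \cite{Baxter} to prove electrostatic inequalities. We will only need the definition.
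\end{remark}

\begin{proposition}\label{prop:size}
If $\rho\leq A$, then $B^h_\rho(p,a)$ contains the Euclidean ball $B$ with center $p$ and radius $\bigl(\frac{3a}{4\pi A}\bigr)^{1/3}$.
\end{proposition}

\begin{proof}
Let $w_0$ be the potential of $A\one_B$, a distribution of total charge $a$. By Newton's theorem, $w_0\leq a|\cdot-p|^{-1}$, with equality on $\partial B$ and strict inequality in $B$. If $w$ is a competitor, then $w-w_0=(w-U^\rho)+(U^\rho-w_0)$ is subharmonic in $B$, upper semicontinuous on $\overline B$ and nonpositive on $\partial B$. Hence $w\leq w_0$ in $B$, and the same holds for $w_*$.
\end{proof}

The next proof follows that of \cite[Theorem 1.1]{Criado}.

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let
\[
h(y)=\sum_{j\neq l}\frac{Z_j}{|y-R_j|}-U^\rho(y).
\]
Moving the nucleus $l$ to $y$, while keeping $\Psi$ fixed, changes the expected energy by $Z_l(h(y)-h(R_l))$. At equilibrium this is nonnegative, so $R_l$ is a global minimum of $h$. Now set
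\[
w(y)=h(R_l)+U^\rho(y)-\sum_{j\neq k,l}\frac{Z_j}{|y-R_j|}.
\]
Then $w-U^\rho$ is subharmonic, and $Z_k|y-R_k|^{-1}-w(y)=h(y)-h(R_l)\geq0$. Thus $w$ is a competitor for $p=R_k$ and $a=Z_k$, and it touches the obstacle at $R_l$. So does $w_*$.
\end{proof}

\section{Density bounds for clamped nuclei}\label{sec:clamped}

Here we prove Theorem \ref{thm:2} and Corollary \ref{cor:limit}. Fix a ground state $\Psi$ of $H=H_N(R)$ and put $E=E_N(R)$. All expectations and operator inequalities are meant in the sense of quadratic forms on $H^1$.

We first isolate the Coulomb singularities. Given pairwise disjoint balls $B(R_k,r_k)$, let $V_0$ be the potential obtained by spreading each charge $Z_k$ uniformly over its ball, and let $v=V-V_0$. Then $V_0$ is bounded, $v\geq0$, and $v$ vanishes outside the balls.

\begin{lemma}\label{lem:v}
Suppose that $Z\leq\lambda$ and $Z_k/r_k\leq\lambda^2$ for all $k$. There is a vector field $F\in H^1(\R^3;\R^3)$ with $|F|\leq\lambda/2$ and $v\leq\dv F+\lambda^2$. Consequently,
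\begin{equation}\label{eq:vform}
\int v|\varphi|^2\leq\tfrac12\|\nabla\varphi\|^2+\tfrac32\lambda^2\|\varphi\|^2,\qquad\varphi\in H^1(\R^3).
\end{equation}
\end{lemma}

\begin{proof}
On $B(R_k,r_k)$ write $t=|x-R_k|$ and $F=\frac{Z_k}{2}\bigl(1-\frac{t}{r_k}\bigr)\frac{x-R_k}{t}$. Elsewhere set $F=0$. On the $k$th ball,
\[
\dv F=\frac{Z_k}{t}-\frac{3Z_k}{2r_k},\qquad v=\frac{Z_k}{t}-\frac{3Z_k}{2r_k}+\frac{Z_kt^2}{2r_k^3},
\]
which gives the first claim. Integrating by parts, $\int v|\varphi|^2\leq\lambda\|\varphi\|\|\nabla\varphi\|+\lambda^2\|\varphi\|^2$, and \eqref{eq:vform} follows.
\end{proof}

In the setting of Theorem \ref{thm:2} we take
\begin{equation}\label{eq:choice}
r_k=(Z_k/\nu)^{1/3},\qquad\kappa=Z+\nu^{1/3}\geq1.
\end{equation}
Then Lemma \ref{lem:v} applies with $\lambda=\kappa$, and $-\Delta V_0\leq3\nu\leq3\kappa^3$.

\begin{definition}
Let $Y=(y_1,\dots,y_m)$, with $0\leq m\leq N$, be distinct points different from the nuclei. We denote by $K_Y$ the operator obtained from \eqref{eq:H} by \emph{freezing} $m$ electrons at $Y$. That is, we delete their kinetic energy and substitute $Y$ for their positions. It acts on antisymmetric functions of the other $N-m$ electrons, and is a number if $m=N$. We let $E(Y)$ be the bottom of its spectrum, so that $E(\emptyset)=E$.
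\end{definition}

The central estimate says that a frozen electron can be released at a bounded cost, whatever the field of the distant charges may be. The comparison of a charge with its spherical averages is the mechanism of the classical arguments in \cite{RNS,Criado,Thoma}. Here we combine it with a localization that makes room for a new fermion.

\begin{proposition}\label{prop:release}
With the choices \eqref{eq:choice},
\[
E(y_1,\dots,y_m)\geq E-\sum_{i=1}^m\bigl(v(y_i)+468\kappa^2\bigr).
\]
\end{proposition}

\begin{proof}
By induction, it is enough to show that $E(Y,y)\geq E(Y)-v(y)-468\kappa^2$ when $Y$ has fewer than $N$ points. Let $X=(x_1,\dots,x_n)$ be the positions of the electrons that remain mobile in $K_{(Y,y)}$. Then $K_{(Y,y)}=T-v(y)-\Phi_X(y)$, where $T$ does not depend on $y$ and
\[
\Phi_X(y)=V_0(y)-\sum_{y'\in Y}\frac1{|y-y'|}-\sum_{j=1}^n\frac1{|y-x_j|}.
\]
Consider the operators
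\[
\Theta(y)=T-E(Y)-\Phi_X(y),\qquad y\notin Y,
\]
and let $\mu$ be the largest number such that $\Theta(y)\geq\mu$ for all $y$. It is finite, because $T$ is bounded below and $V_0$ is bounded. Put $\delta=1/(6\kappa)\leq1/6$. We have to prove that $\mu\geq-13\delta^{-2}$.

Fix $y$, and let $t(X)=\min_j|x_j-y|$, with $t=\infty$ if $n=0$. The function $V_0+\frac12\kappa^3|\cdot-y|^2$ is subharmonic. Hence, for every radial probability density $\eta$ supported in $\overline{B(0,s)}$,
\begin{equation}\label{eq:mean}
\Phi_X(y)\leq(\eta*\Phi_X)(y)+\frac{\kappa^3s^2}{2}-\sum_{j=1}^n\Bigl(\frac1{|y-x_j|}-U^\eta(y-x_j)\Bigr).
\end{equation}
Each term of the last sum is nonnegative by Newton's theorem. We will derive two lower bounds for $\Theta(y)$ from \eqref{eq:mean}.

First, let $\eta$ be uniform on $B(0,6\delta)$. Then $U^\eta\leq1/(4\delta)$, so the sum in \eqref{eq:mean} is at least $1/(4\delta)$ when $t\leq2\delta$. The operator $T-E(Y)-(\eta*\Phi_X)(y)$ is an average of operators $\Theta(z)$, and so it is at least $\mu$. Therefore
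\begin{equation}\label{eq:move}
\Theta(y)\geq\mu-\frac1{12\delta}+\frac1{4\delta}\one_{\{t\leq2\delta\}}.
\end{equation}

Second, let $f\in H^1$ be an antisymmetric function of $n$ electrons that vanishes on $\{t\leq\delta\}$. Let $\phi$ be the normalized first Dirichlet eigenfunction of $B(y,\delta)$, with a fixed spin and extended by zero. The $n+1$ terms in the antisymmetrization of $\phi\otimes f$ have disjoint supports up to null sets, so there are no cross terms in its norm or in its energy. We use it as a trial function for $K_Y$. Since $v\geq0$, we get
\[
E(Y)\|f\|^2\leq\bigl\langle f,\bigl(T+\pi^2\delta^{-2}-(\eta*\Phi_X)(y)\bigr)f\bigr\rangle,
\]
where now $\eta=|\phi(y+\cdot)|^2$. By \eqref{eq:mean} with $s=\delta$,
\begin{equation}\label{eq:stop}
\langle f,\Theta(y)f\rangle\geq-\Bigl(\frac{\pi^2}{\delta^2}+\frac1{432\,\delta}\Bigr)\|f\|^2\geq-\frac{10}{\delta^2}\|f\|^2.
\end{equation}

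To combine the two bounds, define
\[
\vartheta(X)=\sqrt{\delta/12}\,\min\bigl\{1,(t(X)/\delta-1)_+\bigr\}.
\]
This function is symmetric and vanishes on $\{t\leq\delta\}$. As $t$ is $1$--Lipschitz on $\R^{3n}$, it satisfies $|\nabla\vartheta|^2\leq\frac1{12\delta}\one_{\{t\leq2\delta\}}$. The IMS localization formula \cite[Ch.~3]{CFKS} reads
\[
\Theta(y)=\sin\vartheta\,\Theta(y)\sin\vartheta+\cos\vartheta\,\Theta(y)\cos\vartheta-|\nabla\vartheta|^2.
\]
Applying \eqref{eq:stop} to the first term and \eqref{eq:move} to the second, we obtain
\[
\Theta(y)-\mu\geq\Bigl(-\frac{10}{\delta^2}-\mu\Bigr)\sin^2\vartheta+\Bigl(\frac{\one_{\{t\leq2\delta\}}}{4\delta}-\frac1{12\delta}\Bigr)\cos^2\vartheta-\frac{\one_{\{t\leq2\delta\}}}{12\delta}.
\]
Assume that $\mu<-13\delta^{-2}$, so that the first bracket exceeds $3\delta^{-2}$. Where $t\leq2\delta$, we use $\cos^2\vartheta\geq3/4$, and the right hand side is at least $\frac1{8\delta}-\frac1{12\delta}$. Where $t>2\delta$, we have $\sin^2\vartheta\geq\delta/24$, and the right hand side is again at least $\frac1{8\delta}-\frac1{12\delta}$. Thus $\Theta(y)\geq\mu+\frac1{24\delta}$ for every $y$, which contradicts the definition of $\mu$.
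\end{proof}

We now turn to the Schr\"odinger equation. For $Y=(x_1,\dots,x_m)$ and given values of the first $m$ spins, let $\Psi_Y$ be $\Psi$ regarded as a function of the remaining electrons. It is antisymmetric and belongs to $H^1$ for almost every $Y$. Summing over those $m$ spins, we define
\[
\tau^{(m)}(Y)=\frac{N!}{(N-m)!}\sum\|\nabla_Y\Psi_Y\|^2,\qquad
\K^{(m)}(Y)=\frac{N!}{(N-m)!}\sum\langle\Psi_Y,(K_Y-E)\Psi_Y\rangle.
\]
Both functions are integrable, by Hardy's inequality. Since $H$ commutes with permutations, the equation $H\Psi=E\Psi$ may be tested against $H^1$ functions with no symmetry. Testing against $g(Y)\Psi$, with $g\in C^\infty_c$, gives
\begin{equation}\label{eq:local}
\tfrac12\Delta\rho^{(m)}=\tau^{(m)}+\K^{(m)}
\end{equation}
in the sense of distributions. Testing against $G^2\Psi$, with $G$ real, bounded and Lipschitz on $\R^{3N}$, gives
\begin{equation}\label{eq:weight}
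\langle G\Psi,(H-E)G\Psi\rangle=\bigl\||\nabla G|\,\Psi\bigr\|^2.
\end{equation}

The first half of the following proof is the argument of M. and T. Hoffmann-Ostenhof \cite{HO} for the square root of the density.

\begin{lemma}\label{lem:sup}
Let $v$ and $\lambda$ be as in Lemma \ref{lem:v}, and let $b,\eps\geq0$. Suppose that
\[
\K^{(m)}\geq-\Bigl(\sum_{i=1}^mv(x_i)+b\lambda^2\Bigr)\bigl(\rho^{(m)}+\eps\bigr)
\]
almost everywhere. Then there is a constant $D(m,b)\geq1$, depending only on $m$ and $b$, such that for all $a\in\R^{3m}$,
\[
\esssup_{B(a,1/\lambda)}\rho^{(m)}\leq D(m,b)\Bigl(\lambda^{3m}\int_{B(a,2/\lambda)}\rho^{(m)}+\eps\Bigr).
\]
\end{lemma}

\begin{proof}
We omit the superscript $m$. The hypothesis persists if $\eps$ is increased, so we may assume that $\eps>0$. By Cauchy--Schwarz, $|\nabla\rho|^2\leq4\rho\tau$, and hence $\psi=\sqrt{\rho+\eps}$ belongs to $H^1_{\rm loc}$. Let $\rho_n,\tau_n,\K_n$ be convolutions with a sequence of nonnegative mollifiers, and let $\psi_n=\sqrt{\rho_n+\eps}$. Again by Cauchy--Schwarz, $|\nabla\rho_n|^2\leq4\rho_n\tau_n$. So \eqref{eq:local} gives
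\[
\Delta\psi_n=\frac{\Delta\rho_n}{2\psi_n}-\frac{|\nabla\rho_n|^2}{4\psi_n^3}\geq\frac{\K_n}{\psi_n}.
\]
Since $\psi_n\geq\sqrt\eps$, we can pass to the limit and obtain $\Delta\psi\geq\K/\psi$ in the sense of distributions. With $\mathbf F=(F(x_1),\dots,F(x_m))$, the hypothesis and Lemma \ref{lem:v} then imply
\[
\dv(\nabla\psi+\mathbf F\psi)-\mathbf F\cdot\nabla\psi+(m+b)\lambda^2\psi\geq0.
\]
After rescaling lengths by $\lambda$, the coefficients are bounded in terms of $m$ and $b$ only. For nonnegative $H^1$ subsolutions of such an equation, the supremum over a unit ball is at most a constant times the $L^2$ norm over the doubled ball. The constant depends only on the dimension and on the bounds for the coefficients \cite[Theorem 8.17]{GT}. Squaring this estimate proves the lemma.
\end{proof}

The local integrals will be controlled by the Pauli principle, in the following form.

\begin{lemma}\label{lem:pauli}
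Let $\chi(x)=e^{-\lambda|x-a|}$, and let $f\in H^1$ be a normalized antisymmetric function of $N$ electrons. If $\|\nabla_1(\chi(x_1)f)\|\leq s\lambda\|\chi(x_1)f\|$, then $N\|\chi(x_1)f\|^2\leq2s^3$.
\end{lemma}

\begin{proof}
Let $P$ be the projection onto momenta of size at most $2s\lambda$ for the first electron. By hypothesis, $\|(1-P)\chi f\|^2\leq\frac14\|\chi f\|^2$. The one--particle density matrix of $f$ satisfies $0\leq\gamma\leq1$, and $\int\chi^2=\pi\lambda^{-3}$. Hence
\[
\tfrac34N\|\chi f\|^2\leq N\|P\chi f\|^2=\tr(\gamma\,\chi P\chi)\leq\tr(\chi P\chi)=\frac{8s^3}{3\pi}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $a_1,\dots,a_m\in\R^3$, and put
\[
\chi_j(x)=e^{-\kappa|x-a_j|},\qquad n_j=\sum_{i=1}^N\chi_j(x_i)^2.
\]
The function $\sqrt{n_j}$ is symmetric, positive and bounded, and $|\nabla\sqrt{n_j}|\leq\kappa\sqrt{n_j}$. Fix $j\leq m$ and let $G=(n_1\cdots n_{j-1})^{1/2}$, with $G=1$ if $j=1$. Then $|\nabla(\chi_j(x_1)G)|\leq j\kappa\,\chi_j(x_1)G$.

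The function $g=\chi_j(x_1)G\Psi$ is antisymmetric in the electrons $2,\dots,N$, and $H=-\Delta_1+K_{x_1}$. Using \eqref{eq:weight}, Proposition \ref{prop:release} and \eqref{eq:vform}, in this order, we find
\begin{align*}
j^2\kappa^2\|g\|^2\geq\langle g,(H-E)g\rangle&\geq\|\nabla_1g\|^2-\langle g,(v(x_1)+468\kappa^2)g\rangle\\
&\geq\tfrac12\|\nabla_1g\|^2-470\kappa^2\|g\|^2.
\end{align*}
Thus $\|\nabla_1g\|\leq31j\kappa\|g\|$. Lemma \ref{lem:pauli}, applied to $G\Psi/\|G\Psi\|$, gives
\[
\langle\Psi,n_1\cdots n_j\Psi\rangle\leq2(31j)^3\langle\Psi,n_1\cdots n_{j-1}\Psi\rangle.
\]
Iterating, and writing $a=(a_1,\dots,a_m)$, we get
\[
\int_{B(a,2/\kappa)}\rho^{(m)}\leq e^{4m}\int\prod_{j=1}^m\chi_j(x_j)^2\,\rho^{(m)}\leq e^{4m}\langle\Psi,n_1\cdots n_m\Psi\rangle\leq C_m.
\]
Finally, Proposition \ref{prop:release} shows that
\begin{equation}\label{eq:Klower}
\K^{(m)}\geq-\Bigl(\sum_{i=1}^mv(x_i)+468\,m\kappa^2\Bigr)\rho^{(m)}.
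\end{equation}
Lemma \ref{lem:sup} with $\lambda=\kappa$ and $\eps=0$ now yields $\|\rho^{(m)}\|_\infty\leq C_m\kappa^{3m}$, and $\kappa^3\leq4(Z^3+\nu)$.
\end{proof}

\begin{remark}
The only properties of $V_0$ that we used are its boundedness and the inequality $-\Delta V_0\leq3\kappa^3$. So Theorem \ref{thm:2} remains true if one adds a compactly supported positive background of density at most $\nu$, as in jellium. It suffices to include its potential in $V_0$ and to take $\kappa=Z+(6\nu)^{1/3}$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
By Theorem \ref{thm:3}, whose proof does not use the corollary, molecules at equilibrium satisfy the hypothesis of Theorem \ref{thm:2} with $\nu=CZ^3$. So we only need to treat the first case. Take $G=\chi(x_1,\dots,x_m)$ in \eqref{eq:weight}. This gives
\[
\tr\bigl((-\Delta)\chi\gamma^{(m)}\chi\bigr)=\int|\nabla\chi|^2\rho^{(m)}-\int\chi^2\K^{(m)}.
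\]
By \eqref{eq:Klower}, \eqref{eq:vform} and Theorem \ref{thm:2}, this quantity and $\tr(\chi\gamma^{(m)}\chi)$ are bounded in terms of $\chi$, $m$, $Z$ and $\nu$. The Dirichlet Laplacian of a ball containing the support of $\chi$ has compact resolvent. Hence the nonnegative operators $\chi\gamma_j^{(m)}\chi$ form a relatively compact set in trace norm. A diagonal argument over $m$ and over cutoffs equal to $1$ on larger and larger balls finishes the proof.
\end{proof}

\section{Separation distance at equilibrium}\label{sec:equilibrium}

This last section contains the proof of Theorem \ref{thm:3}. From now on $(R,\Psi)$ is a molecule at equilibrium and $E=E_N(R)$. An electron can always be placed far away at an arbitrarily small cost, so
\begin{equation}\label{eq:global}
E_{N-1}(R')\geq E_N(R')\geq E\qquad\text{for every }R'.
\end{equation}

Proposition \ref{prop:release} allows each electron a kinetic energy of order $\kappa^2$, which is too much when the nuclei are dense. At equilibrium there is a better bound. The mean potential attains its maximum next to a nucleus, and if that maximum were large it would pay to remove this nucleus.

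\begin{lemma}\label{lem:remove}
Let $r>0$ be such that $|R_k-R_l|\geq4r$ for all $k\neq l$, and define $V_0$ and $v$ with the radii $r_k=r$. Let $f\in H^1$ be a normalized antisymmetric function of $N-1$ electrons, with density $\rho_f$. Then, for every $x\notin\{R_1,\dots,R_M\}$,
\[
\langle f,(K_x-E)f\rangle\geq-v(x)-\frac{9Z}{r}-\max_k\int_{B(R_k,2r)}\frac{\rho_f(y)}{|y-R_k|}\,dy.
\]
\end{lemma}

\begin{proof}
Put $e=\langle f,H_{N-1}(R)f\rangle-E$ and $\varphi=V_0-U^{\rho_f}$. Then $e\geq0$ by \eqref{eq:global}, and
\[
\langle f,(K_x-E)f\rangle=e-v(x)-\varphi(x).
\]
So we have to bound $S=\sup\varphi$, and we may assume that $S>0$. The function $\varphi$ is continuous, vanishes at infinity and is subharmonic outside the closed balls $\overline{B(R_k,r)}$. Hence $\varphi(y_0)=S$ for some $k$ and some $y_0\in\overline{B(R_k,r)}$.

Send this nucleus to infinity while keeping $f$ fixed. By \eqref{eq:global},
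\[
0\leq e-Z_k\Bigl(\sum_{l\neq k}\frac{Z_l}{|R_k-R_l|}-U^{\rho_f}(R_k)\Bigr)=e-Z_k\Bigl(\varphi(R_k)-\frac{3Z_k}{2r}\Bigr).
\]
Since $1\leq Z_k\leq Z$ and $e\geq0$, we obtain
\begin{equation}\label{eq:center}
\varphi(R_k)\leq e+\frac{3Z}{2r}.
\end{equation}

It remains to compare $S$ with $\varphi(R_k)$. The only smeared nucleus that meets $B=B(R_k,2r)$ is the $k$th one, whose charge density we call $\sigma$. Let $G_B$ be the Green operator of $-\Delta/(4\pi)$ on $B$. In this ball,
\[
S-\varphi=h+G_B\rho_f-G_B\sigma,
\]
where $h$ is harmonic with boundary values $S-\varphi\geq0$. Evaluating at $y_0$ gives
\[
h(y_0)\leq G_B\sigma(y_0)\leq U^\sigma(y_0)\leq\frac{3Z}{2r}.
\]
By Harnack's inequality, $h(R_k)\leq\frac92h(y_0)$. Evaluating now at $R_k$,
\[
S\leq\varphi(R_k)+\frac{27Z}{4r}+\int_B\frac{\rho_f(y)}{|y-R_k|}\,dy.
\]
Together with \eqref{eq:center}, this proves the lemma.
\end{proof}

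The excitation energy $e$, over which we have no control, has cancelled out. This is where the assumption $Z_k\geq1$ is essential. We can now close the argument.

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $A=\|\rho\|_\infty$. The nuclei are distinct, so Theorem \ref{thm:2} applies with some $\nu$ and shows that $A$ is finite. By Theorem \ref{thm:1} and Proposition \ref{prop:size},
\begin{equation}\label{eq:sep}
|R_k-R_l|\geq\Bigl(\frac{3\max\{Z_k,Z_l\}}{4\pi A}\Bigr)^{1/3},\qquad k\neq l.
\end{equation}
Hence the hypothesis of Theorem \ref{thm:2} holds with $\nu=32\pi A/3$, and
\begin{equation}\label{eq:corr}
\|\rho^{(m)}\|_\infty\leq C_m(Z^3+A)^m.
\end{equation}
In view of \eqref{eq:sep} and \eqref{eq:corr}, it is enough to prove that $A\leq CZ^3$. We may therefore assume that $A\geq Z^3$, in which case $\|\rho^{(2)}\|_\infty\leq CA^2$.

Let $r=\frac14\bigl(\frac3{4\pi A}\bigr)^{1/3}$, which is admissible in Lemma \ref{lem:remove} by \eqref{eq:sep}. For almost every $x$, and for each of the two values of the first spin, we apply that lemma to $f=\Psi_x/\|\Psi_x\|$ whenever $\Psi_x\neq0$. Since $N\|\Psi_x\|^2\rho_f(y)\leq\rho^{(2)}(x,y)$, we get
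\[
\K^{(1)}\geq-\Bigl(v+\frac{9Z}{r}\Bigr)\rho-16\pi r^2\|\rho^{(2)}\|_\infty\geq-v\rho-C_*ZA^{4/3}.
\]
Here $C_*\geq1$ is an absolute constant, which we take so large that also $1/r\leq C_*A^{1/3}$. Let $D=D(1,1)$ be the constant in Lemma \ref{lem:sup}, and set
\[
\eps=\frac{A}{2D},\qquad\lambda^2=2DC_*ZA^{1/3}.
\]
Then $Z\leq\lambda$ and $Z/r\leq\lambda^2$, so Lemma \ref{lem:v} applies. Moreover,
\begin{equation}\label{eq:better}
\K^{(1)}\geq-v\rho-\lambda^2\eps\geq-(v+\lambda^2)(\rho+\eps).
\end{equation}

Choose $a\in\R^3$ such that the essential supremum of $\rho$ on $B(a,1/\lambda)$ is at least $3A/4$. Let $\chi(x)=e^{-\lambda|x-a|}$ and $n=\int\chi^2\rho$. Lemma \ref{lem:sup} gives $\frac34A\leq De^4\lambda^3n+\frac12A$, that is,
\begin{equation}\label{eq:An}
A\leq4e^4D\lambda^3n.
\end{equation}
Let $g=\chi(x_1)\Psi$, so that $N\|g\|^2=n$. By \eqref{eq:weight}, \eqref{eq:better} and \eqref{eq:vform},
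\begin{align*}
N\|\nabla_1g\|^2=\lambda^2n-\int\chi^2\K^{(1)}&\leq\lambda^2n+\int v\chi^2\rho+\frac{\pi\eps}{\lambda}\\
&\leq\tfrac12N\|\nabla_1g\|^2+\tfrac52\lambda^2n+\frac{\pi\eps}{\lambda}.
\end{align*}
From \eqref{eq:An} we have $\pi\eps/\lambda\leq2\pi e^4\lambda^2n$. Therefore
\[
\|\nabla_1g\|^2\leq(5+4\pi e^4)\lambda^2\|g\|^2,
\]
and Lemma \ref{lem:pauli} shows that $n\leq C$. Going back to \eqref{eq:An},
\[
A\leq C\lambda^3\leq CZ^{3/2}A^{1/2}.
\]
Hence $A\leq CZ^3$, as required.
\end{proof}

\end{document}
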